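\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{nota}[thm]{Notation}
\renewcommand{\qedsymbol}{$\blacksquare$}
\numberwithin{equation}{thm}
\def\A{\mathbb{A}}
\def\a{\mathfrak{a}}
\def\ara{\operatorname{ara}}
\def\cc{\mathfrak{c}}
\def\cd{\operatorname{cd}}
\def\CH{\operatorname{CH}}
\def\ge{\geqslant}
\def\H{\mathrm{H}}
\def\I{\mathcal{I}}
\def\LL{\mathcal{L}}
\def\le{\leqslant}
\def\m{\mathfrak{m}}
\def\OO{\mathcal{O}}
\def\PP{\mathbb{P}}
\def\q{\mathfrak{q}}
\def\Spec{\operatorname{Spec}}
\def\supp{\operatorname{supp}}
\def\V{\mathrm{V}}
\begin{document}
\title{Cohomological dimensions of closed subsets and numbers of defining equations}
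\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $R$ be an excellent regular local ring of dimension $n$ with algebraically closed residue field.
We prove that an ideal of $R$ has cohomological dimension less than $n$ if and only if it is generated by $n-1$ elements up to radical.
We also prove that a closed subset of affine $n$-space over an algebraically closed field is the zero set of $n-1$ polynomials if and only if it has no isolated point.
In particular, every curve in $\mathbb{C}^n$ is a set-theoretic complete intersection, for every $n$.
\end{abstract}
\maketitle

\section{Introduction}

The {\em cohomological dimension} $\cd I$ of an ideal $I$ of a noetherian ring $R$ is the largest $i$ with $\H^i_I(R)\ne0$.
It is bounded above by the {\em arithmetic rank} $\ara I$, the least number of elements generating $I$ up to radical, and this bound is one of the main reasons for studying it.
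Let $R$ be a regular local ring of dimension $n$.
By the Hartshorne--Lichtenbaum theorem \cite{H}, one has $\cd I\le n-1$ exactly when $\dim R/I>0$.
The bound $n-2$ is treated in \cite{HL,O,PS,Sc}, and the bound $n-3$ in \cite{DT,Ma,V}.
Matsui, Nam, Takahashi, Tri and Yen \cite{MNTTY} have shown that $\cd I\le n-1$ is also equivalent to a closure property, called $(n-1)$-wideness, of the category $\supp^{-1}\mathrm{D}(I)$ of modules whose local cohomology supported at $I$ vanishes in all degrees.
None of these results produces equations, and one would like to know whether the Hartshorne--Lichtenbaum vanishing is always caused by the existence of $n-1$ of them.

For $\dim R/I=1$, this is the local form of the classical problem of whether every curve is a set-theoretic complete intersection.
Improving a bound of Kronecker, Storch \cite{St} and Eisenbud and Evans \cite{EE} proved that every closed subset of $\A^n$ is defined by $n$ equations.
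By work of Ferrand \cite{Fe}, Szpiro \cite{Sz}, Boraty\'nski \cite{Bo} and Mohan Kumar \cite{MK}, $n-1$ equations suffice for a curve which is locally a complete intersection.
In positive characteristic, Cowsik and Nori \cite{CN} proved the same for all curves, and Lyubeznik \cite{L1,L2} for all closed subsets without isolated points; both rely on the Frobenius map.
In characteristic zero there are results on special classes of singular curves; see \cite{Br,GS,Moh} for instance.
(The case of one-dimensional primes of power series rings is claimed, by a different method, in the preprint \cite{As}. The later paper \cite{GS} treats it as open, and we do not use \cite{As}.)

In this paper we settle these problems over algebraically closed fields, for closed subsets of any dimension and codimension.

\begin{thm}[Theorems \ref{local}, \ref{affine} and \ref{chow}]\label{main}
Let $k$ be an algebraically closed field, and let $n\ge2$.
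\begin{enumerate}[\rm(1)]
\item
Let $R$ be an excellent regular local ring of dimension $n$ with residue field $k$.
The following are equivalent for a proper ideal $I$ of $R$.\\
{\rm(a)} $\ara I\le n-1$.\quad
{\rm(b)} $\cd I\le n-1$.\quad
{\rm(c)} $\supp^{-1}\mathrm{D}(I)$ is $(n-1)$-wide.\quad
{\rm(d)} $\dim R/I>0$.
\item
A closed subset of $\A^n_k$ is the zero set of $n-1$ polynomials if and only if it has no isolated point.
In particular, every curve in $\A^n_k$ is a set-theoretic complete intersection.
\item
Suppose that $k$ has characteristic zero.
Let $X$ be a smooth affine variety of dimension $n$ over $k$, and let $C\subseteq X$ be a curve with irreducible components $C_1,\dots,C_s$.
Then $C$ is a set-theoretic complete intersection in $X$ if and only if $\sum a_i[C_i]=0$ in $\CH_1(X)$ for some positive integers $a_i$.
\end{enumerate}
\end{thm}

In (1), the new implication is (d) $\Rightarrow$ (a), and the ring may have mixed characteristic, ramified or not.
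In (2), the new case is characteristic zero.
We do not treat fields that are not algebraically closed.

The main step is to show that a curve in a regular scheme supports a local complete intersection.
After blowing up a singular point, we may assume by induction that the strict transform supports such a scheme $Z$.
Then $Z$ is a Cartier divisor on a complete intersection surface, and we want a multiple of it to be principal away from the exceptional divisor.
For this we attach further components to the surface, which carry the class of $NZ$ step by step to planes, where it becomes trivial.
Then we smooth the resulting reducible surface.
The number of new components does not depend on $N$, so for large $N$ the smoothing parameters have very high order and can be prescribed independently.
They are then used to glue trivializations on the components.
The idea of attaching components and smoothing comes from \cite{KMM}, and the dependence of a twisted line bundle on the smoothing parameters is familiar from limit linear series \cite{EH,EM}.
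We pass from curves to arbitrary closed subsets by an induction on dimension, in the spirit of \cite{EE,L2}.

The paper is arranged in the following way.
Section 2 collects elementary facts on surfaces in the blow-up of a regular local ring.
In Section 3 we construct the reducible surface and its smoothing.
In Section 4 we apply this to curves and prove Theorem \ref{main}(3).
Section 5 deals with closed subsets of higher dimension and completes the proof of Theorem \ref{main}.

\section{Surfaces and arcs in the blow-up of a regular local ring}

We first fix the setting.

\begin{conv}
All rings are commutative, and all rings and schemes are noetherian.
A closed subscheme $Z$ of a regular scheme is {\em lci} if it is locally defined by a regular sequence, and $[Z]$ denotes its fundamental cycle.

In Sections 2 and 3, $(R,\m,k)$ is a complete regular local ring of dimension $n\ge3$ with $k$ algebraically closed, and $r=n-2$.
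Let $Y$ be the blow-up of $\Spec R$ at $\m$, let $E\cong\PP_k^{n-1}$ be the exceptional divisor, and put $\OO(1)=\m\OO_Y=\OO_Y(-E)$.
The letter $x$ denotes a local equation of $E$.
We identify $Y\setminus E$ with $\Spec R\setminus\{\m\}$.
As $Y$ is proper over $R$, every nonempty closed subset of $Y$ meets $E$.
\end{conv}

\begin{dfn}
\begin{enumerate}[(1)]
\item
A {\em form of degree $e\ge0$} is an element $f\in\m^e=\H^0(Y,\OO(e))$, regarded as a section of $\OO(e)$.
Its local equation is $f/x^e$, and its restriction to $E$ is denoted by $\bar f$.
A form of degree $e+j$ may be regarded as one of degree $e$, which multiplies its local equation by $x^j$.
\item
A {\em surface of type $(e_1,\dots,e_r)$} is the zero scheme $S\subseteq Y$ of forms of degrees $e_1,\dots,e_r\ge1$ such that $S\cap E$ has dimension one.
The local equations of these forms, together with $x$, are then a regular sequence at each point of $S\cap E$.
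\item
An {\em arc} is a closed subscheme $q=\Spec\OO_q$ of $Y$, finite over $R$, such that $\OO_q$ is a discrete valuation ring with uniformizer $x$.
\end{enumerate}
\end{dfn}

Arcs correspond to regular curves in $\Spec R$, as the next proposition shows.

\begin{prop}\label{arc}
\begin{enumerate}[\rm(1)]
\item
Let $T\subseteq Y$ be a closed subscheme locally defined by $n-1$ equations.
If $T\cap E$ is finite and reduced, then $T$ is a disjoint union of arcs, one through each point of $T\cap E$.
\item
Let $q$ be an arc.
Then $\m^j\to\H^0(q,\OO(j))$ is surjective for all $j\ge0$.
Every hyperplane of $E$ through the point $q\cap E$ is defined by $\bar f$ for some linear form $f$ vanishing on $q$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The scheme $T$ is proper over $R$ with finite closed fibre.
So it is finite over $R$, and is a disjoint union of spectra of local rings.
Each of these rings has positive dimension and maximal ideal $(x)$.

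(2) By Nakayama's lemma $R\to\OO_q$ is surjective, which gives the first assertion.
The kernel is generated by $n-1$ members of a regular system of parameters.
Their restrictions to $E$ are linearly independent and vanish at $q\cap E$, which gives the second.
\end{proof}

Next we lift sections from the exceptional curve of a surface.

\begin{prop}\label{lift}
Let $S$ be a surface of type $(e_1,\dots,e_r)$ such that $D=S\cap E$ is reduced.
Let $\LL$ be a line bundle on $S$.
\begin{enumerate}[\rm(1)]
\item
If $\LL$ is trivial on $S\cap lE$ for some $l\ge e_1+\cdots+e_r$, then $\LL$ is trivial.
\item
If $e_1=\cdots=e_r=1$ and $\deg\LL|_D=0$, then $\LL$ is trivial.
\item
If $D$ is integral and $\deg\LL|_D\ge2p_a(D)$, then $\H^0(S,\LL)\to\H^0(D,\LL|_D)$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
There are exact sequences $0\to\LL(j)|_D\to\LL|_{S\cap(j+1)E}\to\LL|_{S\cap jE}\to0$.
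Suppose that $\H^1(D,\LL(j)|_D)=0$ for all $j\ge l$.
As $R$ is complete, the theorem on formal functions shows that every section of $\LL$ on $S\cap lE$ lifts to $S$.
If the section vanishes nowhere, then neither does its lift.
In (1) the required vanishing follows from Serre duality, because $\omega_D=\OO_D(\sum e_i-n)$.
In (2) and (3) it holds with $l=1$ for degree reasons; note that $D$ is a line in (2).
\end{proof}

We shall need hyperplanes in general position through the points of a divisor in a given class.

\begin{dfn}
Let $\Sigma$ be a finite set of closed points of $E$.
A finite family of hypersurfaces of $E$ is {\em transversal off $\Sigma$} if, at each closed point outside $\Sigma$, the local equations of the members passing through that point are part of a regular system of parameters of $E$.
In particular, at most $n-1$ members pass through such a point.
\end{dfn}

\begin{prop}\label{gen}
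Let $\mathcal{H}$ be a family which is transversal off $\Sigma$.
Let $D\subseteq E$ be an integral curve, and let $\LL$ be a line bundle on $D$ of degree $g\ge2p_a(D)+n$.
Then there are a divisor $p_1+\cdots+p_g\in|\LL|$ consisting of distinct smooth points of $D$, and hyperplanes $H_j\ni p_j$ disjoint from $\Sigma$, such that $\mathcal{H}$ together with $H_1,\dots,H_g$ is transversal off $\Sigma$.
\end{prop}

\begin{proof}
Call a tuple of hyperplanes good if they miss $\Sigma$ and form, together with $\mathcal{H}$, a family which is transversal off $\Sigma$.
A $g$-tuple is good as soon as all its subtuples of length $n$ are good.
By Bertini's theorem, a general $n$-tuple is good.
Let $D^\circ$ be the smooth locus of $D\setminus\Sigma$.
The variety of pairs $(p,H)$ with $p\in D^\circ\cap H$ is irreducible and dominates the space of hyperplanes.
Hence there is a dense open subset $\Omega$ of $(D^\circ)^n$ such that, for $(p_1,\dots,p_n)\in\Omega$, general hyperplanes $H_j\ni p_j$ form a good tuple.

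By Riemann--Roch and duality, every subscheme of $D$ of length at most $n$ imposes independent conditions on $|\LL|$.
So a general member of $|\LL|$ is reduced and contained in $D^\circ$.
Since $(D^\circ)^n\setminus\Omega$ has dimension less than $n$, any $n$ distinct points of a general member form a tuple in $\Omega$.
Take such a member, and general hyperplanes through its points.
\end{proof}

\section{Smoothing a reducible surface}

We start with the combinatorial data which will index the components of our surface.

\begin{nota}\label{tree}
Let $d,z,g$ be positive integers such that $\delta:=d^r$ divides $g$.
\begin{enumerate}[(1)]
\item
Take a rooted tree with levels $T_0=\{*\},T_1,\dots,T_r$, in which $*$ has $g$ children and each vertex of $T_1,\dots,T_{r-1}$ has $g+1$ children.
Put $T_i'=T_i\sqcup\{0_i\}$ for $1\le i\le r$.
Set $e(0_i)=d$, and $e(\gamma)=1$ for $\gamma\in T_i$.
\item
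Put $A=T_1'\times\cdots\times T_r'$ and $o=(0_1,\dots,0_r)$.
For $\alpha\in A$ set $\delta_\alpha=\prod_ie(\alpha_i)$.
We call $\alpha,\beta\in A$ {\em adjacent}, and write $\alpha\sim\beta$, if they differ in exactly one coordinate $i$.
In this case put $e_{\alpha\beta}=e(\beta_i)$.
Note that $\delta_\alpha e_{\alpha\beta}=\delta_\beta e_{\beta\alpha}$.
\item
For $\alpha\ne o$, let $\alpha^+$ be obtained from $\alpha$ by replacing $\alpha_i$ with $0_i$ for the largest $i$ such that $\alpha_i\ne0_i$.
Order each $T_i'$ so that $0_i$ is largest, and order $A$ lexicographically.
Then $\alpha^+>\alpha$.
\item
For $\gamma\in T_s$ put $[\gamma]=(\gamma_1,\dots,\gamma_s,0_{s+1},\dots,0_r)$, where $*,\gamma_1,\dots,\gamma_s=\gamma$ is the path from the root.
Thus $[*]=o$, and $[\gamma']^+=[\gamma]$ for each child $\gamma'$ of $\gamma$.
\item
For $\alpha\ne o$ define an integer $b_\alpha$ as follows.
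If $\alpha=[\gamma]$ with $\gamma\in T_s$, then $b_\alpha=-g/\delta_\alpha$ for $s<r$ and $b_\alpha=1$ for $s=r$.
Otherwise $b_\alpha=0$.
Since $\#T_s=g(g+1)^{s-1}$, one has $\sum_{\alpha\ne o}\delta_\alpha b_\alpha=g$.
\end{enumerate}
\end{nota}

The following proposition supplies the orders of vanishing of the function that we are going to construct.

\begin{prop}\label{flow}
Let $m_0$ be a positive integer.
There exist a positive multiple $N$ of $\delta$, positive integers $h_\alpha$ for $\alpha\in A$, and positive rational numbers $c_{\alpha\beta}$ for adjacent $\alpha>\beta$ which satisfy the following, where $c_{\beta\alpha}:=-c_{\alpha\beta}$ and $b_o:=(Nz-g)/\delta$.
\begin{enumerate}[\rm(1)]
\item
One has $h_\alpha=b_\alpha+\sum_{\beta\sim\alpha}c_{\beta\alpha}e_{\alpha\beta}$ for all $\alpha\in A$.
\item
For adjacent $\alpha>\beta$, both $(h_\alpha-h_\beta)/c_{\alpha\beta}$ and $(h_\alpha-h_\beta)/(c_{\alpha\beta}+1)$ are integers at least $m_0$.
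\end{enumerate}
\end{prop}

\begin{proof}
We go through $A$ in increasing order.
At $\alpha$ we choose $h_\alpha$ and the numbers $c_{\beta\alpha}$ with $\beta>\alpha$; those with $\beta<\alpha$ are then already known.
Let $\Pi$ be the product of the numerators of $c$ and $c+1$ for all positive numbers $c$ chosen so far.
Define $h_\alpha$ by adding a positive multiple of $m_0z\delta\Pi$ to the previous value of $h$ (to $0$ at the first step).
If $\alpha\ne o$, put $c_{\beta\alpha}=1$ for all adjacent $\beta>\alpha$ other than $\alpha^+$, and define $c_{\alpha^+\alpha}$ by the equation in (1).
This number is positive if we take $h_\alpha$ large enough.

Condition (2) holds by construction, and so does (1) for $\alpha\ne o$.
Put $N=\frac1z\sum_\alpha\delta_\alpha h_\alpha$, which is a multiple of $\delta$.
Then $\sum_\alpha\delta_\alpha b_\alpha=Nz=\sum_\alpha\delta_\alpha h_\alpha$, while $\sum_\alpha\sum_{\beta\sim\alpha}c_{\beta\alpha}\delta_\alpha e_{\alpha\beta}=0$ by antisymmetry.
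Hence (1) holds for $o$ as well.
\end{proof}

Now we prove the key result of the paper.
The freedom in the choice of the $F_i'$ will be used to descend from the completion.

\begin{thm}\label{key}
Let $Z$ be a nonempty closed subscheme of $Y$ which is locally defined by $n-1$ equations and meets $E$ in a finite set $\Sigma$.
Let $\I$ be its ideal sheaf.
For every sufficiently large $d$ there exist integers $d_1,\dots,d_r\ge d$ and $K,M\ge1$, and forms $F_i\in\H^0(Y,\I(d_i))$, such that the following hold for any choice of $F_i'\in F_i+\m^M\H^0(Y,\I(d_i))$.
\begin{enumerate}[\rm(1)]
\item
At each point of $\Sigma$, the local equations of $F_1',\dots,F_r'$ are part of a minimal system of generators of $\I$.
\item
There is $G\in\m$ such that $F_1',\dots,F_r',G$ is an $R$-regular sequence which generates the ideal sheaf $(F_1',\dots,F_r')+\I^K$ on $Y\setminus E$.
\end{enumerate}
\end{thm}

\begin{proof}
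{\em Step 1. The first component.}
At a point of $\Sigma$, the $n-1$ equations of $Z$ and $x$ form a system of parameters, and hence a regular sequence.
Let $d\ge2$ be such that $\I(d-1)$ is globally generated.
Then $\I(d)$ is globally generated, and its sections define an immersion of $E\setminus\Sigma$ into a projective space.
Choose general forms $f_{0_1},\dots,f_{0_r}\in\H^0(Y,\I(d))$.
At each point of $\Sigma$ they generate $\I$ together with one more local function $\zeta$.
By Bertini's theorems the $\bar f_{0_i}$ are transversal off $\Sigma$, and they cut out an irreducible curve in $E\setminus\Sigma$.
Thus the $f_{0_i}$ define a surface $S_o$, and the Cohen--Macaulay curve $D_o=S_o\cap E$ is integral.
The scheme $Z$ is a Cartier divisor on $S_o$ with local equation $\zeta$.
Its degree on $D_o$ is the length $z$ of $Z\cap E$.

{\em Step 2. Numerical data.}
Choose a multiple $g$ of $d^r$ such that $g\ge2p_a+n$ for every complete intersection curve in $E$ whose equations have degrees $1$ or $d$.
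Adopt Notation \ref{tree}, and put
$$
\textstyle d_i=d+\#T_i,\qquad l=d_1+\cdots+d_r,\qquad\nu=\sum_{\alpha\sim\beta,\,\alpha>\beta}\delta_\alpha e_{\alpha\beta},\qquad m_0=l+2\nu.
$$
Take $N$, $h_\alpha$, $c_{\alpha\beta}$ and $b_o$ from Proposition \ref{flow}, and let $\lambda\ge1$ be a common denominator of the $c_{\alpha\beta}$.
All these numbers are fixed before any further form is chosen.

{\em Step 3. The other components.}
For each vertex $\gamma\ne*$ of the tree we shall choose a linear form $f_\gamma$ and an arc $q_\gamma$.
For $\alpha\in A$ we denote by $S_\alpha$ the zero scheme of $f_{\alpha_1},\dots,f_{\alpha_r}$, once these forms are chosen, and put $D_\alpha=S_\alpha\cap E$.
We maintain the following conditions.
\begin{enumerate}[(i)]
\item
The restrictions to $E$ of all chosen forms are transversal off $\Sigma$, and the hyperplanes $\bar f_\gamma=0$ miss $\Sigma$.
\item
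The arc $q_\gamma$ is contained in $S_{[\gamma]}\cap S_{[\gamma]^+}$.
\end{enumerate}
By (i), each $D_\alpha$ with $\alpha\ne o$ is a smooth complete intersection curve, and hence integral, of degree $\delta_\alpha$.
Distinct nonadjacent $S_\alpha$ and $S_\beta$ are disjoint.
If $\alpha\sim\beta$, then $S_\alpha\cap S_\beta$ is a disjoint union of $\delta_\alpha e_{\alpha\beta}$ arcs by Proposition \ref{arc}(1).
We call these arcs the {\em nodes} between $\alpha$ and $\beta$.
Each is a Cartier divisor on $S_\alpha$, and their sum has class $\OO(e_{\alpha\beta})$ on $S_\alpha$.
By (ii), the arc $q_\gamma$ is a node.

We proceed from the root, treating all children of a vertex $\gamma\notin T_r$ at once.
Put $\alpha=[\gamma]$, and consider on $S_\alpha$ the line bundle
$$
\LL=\OO(NZ)(-b_o)\ \text{ if }\gamma=*,\qquad\LL=\OO(q_\gamma)(-b_\alpha)\ \text{ if }\gamma\ne*.
$$
Its degree on $D_\alpha$ is $g$ in the first case and $g+1$ in the second, that is, the number of children of $\gamma$.
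Apply Proposition \ref{gen} to $\LL|_{D_\alpha}$ and the forms chosen so far.
By Propositions \ref{lift}(3) and \ref{arc}(1), the resulting divisor on $D_\alpha$ lifts to a divisor of $\LL$ which is a disjoint union of arcs.
Label them $q_{\gamma'}$ by the children $\gamma'$ of $\gamma$.
By Proposition \ref{arc}(2), the resulting hyperplanes come from linear forms $f_{\gamma'}$ vanishing on $q_{\gamma'}$.
Conditions (i) and (ii) are preserved.

When all forms have been chosen, define a Cartier divisor $Q_\alpha$ on $S_\alpha$ by
$$
\textstyle Q_o=NZ-\sum_{\gamma'\in T_1}q_{\gamma'},\qquad Q_{[\gamma]}=q_\gamma-\sum_{\gamma'\text{ a child of }\gamma}q_{\gamma'}\quad(\gamma\ne*),
$$
and $Q_\alpha=0$ for the remaining $\alpha$.
Then
\begin{equation}\label{class}
\OO_{S_\alpha}(Q_\alpha)\cong\OO_{S_\alpha}(b_\alpha)\quad\text{for all }\alpha\in A.
\end{equation}
For $\alpha=[\gamma]$ with $\gamma\in T_r$ this is Proposition \ref{lift}(2), and in the other cases it holds by construction.

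{\em Step 4. Functions on the components.}
There are $\nu$ nodes.
By (i) they are disjoint from each other and from $Z$.
Let $q$ be a node between $\alpha>\beta$.
We say that $q$ {\em leaves} $\alpha$ and {\em enters} $\beta$, and we denote by $i(q)$ the coordinate in which $\alpha$ and $\beta$ differ.
Put $c_q=c_{\alpha\beta}+1$ if $q$ is one of the $q_\gamma$, and $c_q=c_{\alpha\beta}$ otherwise.
Set
$$
w_q=\lambda c_q,\qquad m_q=(h_\alpha-h_\beta)/c_q.
$$
These are positive integers with $m_q\ge m_0$ and $m_qw_q=\lambda(h_\alpha-h_\beta)$.
On each $S_\alpha$ consider the Cartier divisor
$$
\textstyle\Delta_\alpha=\lambda h_\alpha E+\sum_{q\text{ enters }\alpha}w_qq-\sum_{q\text{ leaves }\alpha}w_qq\quad(+\,\lambda NZ\text{ if }\alpha=o).
$$
It equals $\lambda h_\alpha E+\lambda Q_\alpha+\sum_{\beta\sim\alpha}\lambda c_{\beta\alpha}(S_\alpha\cap S_\beta)$.
As $E$ has class $\OO(-1)$, it is principal by \eqref{class} and Proposition \ref{flow}(1).
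Fix a meromorphic function $G_\alpha$ on $S_\alpha$ with divisor $\Delta_\alpha$.

Put $P_i=\prod_{j\in T_i'}f_j$, a form of degree $d_i$.
Let $q$ be a node between $\alpha>\beta$, let $i=i(q)$, and fix a local equation $x$ of $E$ at the point $q\cap E$.
There we can write $P_i/x^{d_i}=uv$, where $u$ and $v$ are, up to units, the local equations of $f_{\alpha_i}$ and $f_{\beta_i}$ respectively.
Put $y_j=P_j/x^{d_j}$ for $j\ne i$.
Then $x,u,v$ and the $y_j$ form a regular system of parameters of $Y$.
The schemes $S_\alpha$, $S_\beta$ and $q$ are defined by $(u,y)$, $(v,y)$ and $(u,v,y)$ respectively.
Hence
\begin{equation}\label{lead}
G_\alpha=a_\alpha x^{\lambda h_\alpha}v^{-w_q},\qquad G_\beta=a_\beta x^{\lambda h_\beta}u^{w_q}
\end{equation}
with local units $a_\alpha$ on $S_\alpha$ and $a_\beta$ on $S_\beta$.
Choose $t_q\in\OO_q^\times$ such that
\begin{equation}\label{root}
t_q^{w_q}a_\beta/a_\alpha\ \text{ has finite order in }(\OO_q/x^l\OO_q)^\times.
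\end{equation}
If $k$ has characteristic zero, take a $w_q$th root of $a_\alpha/a_\beta$ by Hensel's lemma.
If $k$ has characteristic $p>0$, a root modulo $x$ is enough, because the image of $1+x\OO_q$ in $(\OO_q/x^l\OO_q)^\times$ is killed by $p^l$.
Let $\mu\ge1$ be a common multiple of the orders in \eqref{root}.

{\em Step 5. The smoothing.}
Let $q$ be a node and $i=i(q)$.
Choose $\varphi\in\H^0(Y,\I(d))$ not vanishing at $q\cap E$.
For each other node $q'$, choose a linear form $\ell_{q'}$ vanishing on $q'$ but not at $q\cap E$.
Since $m_q\ge2\nu$, Proposition \ref{arc}(2) gives a form $\psi$ of degree $d_i+m_q-d-2(\nu-1)$ such that the form
$$
\textstyle\varepsilon_q=\varphi\,\psi\prod_{q'\ne q}\ell_{q'}^2
$$
of degree $d_i+m_q$ has a local equation at $q\cap E$ which restricts to $t_q$ on $q$.
Regard $\varepsilon_q$ as a form of degree $d_i$, and put
$$
\textstyle F_i=P_i-\sum_{i(q)=i}\varepsilon_q,\qquad M=l+\max_qm_q,\qquad K=\mu\lambda N.
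$$
Let $F_i'$ be as in the statement, and let $S$ be their zero scheme.
The local equation of $F_i'-P_i$ lies in $x^l\I$ everywhere.
At a point of $\Sigma$ the local equation of $P_i$ is a unit multiple of that of $f_{0_i}$.
So (1) holds, and $Z$ is a Cartier divisor on $S$ with the same local equations $\zeta$ as on $S_o$.

Also, $W:=S\cap lE$ is defined in $lE$ by $P_1,\dots,P_r$.
Thus $S$ is a surface of type $(d_1,\dots,d_r)$, and $D=S\cap E=\bigcup_\alpha D_\alpha$ is reduced.
Put $W_\alpha=S_\alpha\cap lE$.
At a point of $D_\alpha$ not on a node, $W$ coincides with $W_\alpha$.
At the closed point of a node, $W$ is defined by
$$
(x^l,y,uv)=(x^l,y,u)\cap(x^l,y,v).
$$
Hence $W$ is obtained by gluing the $W_\alpha$ along the schemes $q\cap lE=\Spec\OO_q/x^l\OO_q$.

Let $q$ be a node, and let $t=\varepsilon_q/x^{d_i+m_q}$, a unit at $q\cap E$.
We claim that in the local ring of $S$ at $q\cap E$ there are elements $u',v',t'$ with
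\begin{equation}\label{morse}
u'v'=x^{m_q}t',\qquad(u',v',t')\equiv(u,v,t)\pmod{x^l}.
\end{equation}
We compute in this local ring modulo $x^M$.
Put $\q=(u,v,y)$.
For $q'\ne q$, the local equation of $\varepsilon_{q'}$ as a form of degree $d_{i(q')}$ lies in $x^l\q^2$.
So the equations of $S$ say that the $y_j$ and $uv-x^{m_q}t$ belong to $x^l\q^2$.
By Nakayama's lemma $\q=(u,v)$.
Suppose that $uv-x^{m_q}t=x^j(au^2+buv+cv^2)$ with $j\ge l$.
Then $u_1=u-x^j(bu+cv)$ and $v_1=v-x^jau$ again generate $\q$, and $u_1v_1-x^{m_q}t\in x^{2j}\q^2$.
Repeating this finitely many times, we reach $u'v'\equiv x^{m_q}t$ modulo $x^M$.
As $M\ge m_q+l$, the claim follows.

{\em Step 6. Gluing.}
We define an effective Cartier divisor $\Theta$ on $S$ supported on $D$.
At a closed point of $D_\alpha$ not on a node, its local equation is $x^{\lambda h_\alpha}$.
At the closed point of a node $q$ between $\alpha>\beta$, its local equation is
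$$
\theta=x^{\lambda h_\beta}(u')^{w_q}=x^{\lambda h_\alpha}(t'/v')^{w_q},
$$
where the equality comes from \eqref{morse}.
These equations are compatible.
Indeed, in a punctured neighborhood of $q\cap E$, the function $u'$ is a unit off $D$ and along $D_\beta$, while $v'$ is a unit along $D_\alpha$.
Put $\Delta=\Theta+\lambda NZ$.

For each $\alpha$ there is an isomorphism $\OO_S(-\Delta)|_{W_\alpha}\cong\OO_{S_\alpha}(-\Delta_\alpha)|_{W_\alpha}$, described as follows.
Away from the nodes both divisors have the local equations $x^{\lambda h_\alpha}$, multiplied by $\zeta^{\lambda N}$ at the points of $\Sigma$, and we match these generators.
At a node $q$ between $\alpha>\beta$, we send the generator $\theta$ to $x^{\lambda h_\alpha}(t/v)^{w_q}$ on $W_\alpha$ and to $x^{\lambda h_\beta}u^{w_q}$ on $W_\beta$.
The transition functions agree by the congruences in \eqref{morse}.

In this way $G_\alpha$ gives a nowhere vanishing section of $\OO_S(-\Delta)|_{W_\alpha}$.
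By \eqref{lead}, the two sections meeting at $q$ are $a_\alpha t^{-w_q}\theta$ and $a_\beta\theta$.
By \eqref{root}, their $\mu$th powers agree on $q\cap lE$.
Hence $\OO_S(-\mu\Delta)$ is trivial on $W$, and so it is trivial on $S$ by Proposition \ref{lift}(1).
This means that $\mu\Delta$ is the divisor of a regular function on $S$.
On $S\setminus E$ this function defines $KZ$.

The initial forms of $F_1',\dots,F_r'$ are $\bar P_1,\dots,\bar P_r$, which form a regular sequence.
So $R/(F_1',\dots,F_r')$ is Cohen--Macaulay of dimension two, and its punctured spectrum is $S\setminus E$.
Our function on $S\setminus E$ therefore comes from an element $G\in R$.
The zero set of $F_1',\dots,F_r',G$ in $\Spec R$ is the image of $Z$, which has dimension one.
This proves (2).
\end{proof}

\section{Local complete intersection structures on curves}

In this section we apply Theorem \ref{key} along a resolution of a curve.

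\begin{dfn}
A {\em curve} in a regular scheme $X$ is a reduced, nowhere dense, closed subscheme $C$ which is affine and all of whose irreducible components have dimension one.
We call $C$ {\em admissible} if its normalization is finite and the residue fields at its singular points are algebraically closed.
\end{dfn}

We recall some known constructions.

\begin{rem}\label{known}
Over a ring of dimension one, a finitely generated projective module of constant rank is determined by its rank and determinant.
Let $B$ be a ring.
In (1) and (2), let $J$ be an ideal locally generated by a regular sequence of length $c\ge1$, with $\dim B/J=1$.
\begin{enumerate}[(1)]
\item
Choose $b_1,\dots,b_{c-1}\in J$ giving a basis of a direct summand of $J/J^2$, and put $J_m=(b_1,\dots,b_{c-1})+J^m$ for $m\ge1$.
Locally along $\V(J)$ one has $J=(b_1,\dots,b_{c-1},b)$ and $J_m=(b_1,\dots,b_{c-1},b^m)$.
So $J_m$ defines an lci scheme whose cycle is $m$ times that of $J$.
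If $J/J^2$ is free, then so is $J_m/J_m^2$, and $B/J_m$ has a filtration with $m$ factors $B/J$.
\item
(Ferrand \cite{Fe})
Let $c\ge2$.
Write $J/J^2=P\oplus L$ with $L=\det(J/J^2)^{-1}$, and let $J'\subseteq J$ be the preimage of $P$.
Then $J'$ defines an lci scheme whose cycle is twice that of $J$.
The exact sequence $0\to L^{\otimes2}\to J'/JJ'\to P\to0$ shows that $J'/JJ'$, and hence $J'/J'^2$, is free.
\item
(Boraty\'nski \cite{Bo})
If $J$ is any ideal with $J=(b_1,\dots,b_c)+J^2$, then $(b_1,\dots,b_{c-1})+J^{(c-1)!}$ is a quotient of a projective module $P$ of rank $c$.
When $B$ is a polynomial ring over a field, $P$ is free by the Quillen--Suslin theorem, so that $\ara J\le c$.
When $J$ is locally a complete intersection of height $c$, one can take $P$ with $[P]-[B^c]=-[B/J]$ in $K_0(B)$; see \cite[Theorem 2.2]{Mu}.
\end{enumerate}
\end{rem}

The next theorem makes these constructions available for arbitrary singular curves.

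\begin{thm}\label{lci}
Let $C$ be an admissible curve in a regular scheme $X$.
Let $\Gamma$ be a linear combination of all the irreducible components of $C$ with positive integer coefficients.
Then some positive multiple of $\Gamma$ is the cycle of an lci subscheme of $X$.
\end{thm}

\begin{proof}
We use induction on the length $\delta(C)$ of $\overline{\OO}_C/\OO_C$, where $\overline{\OO}_C$ is the normalization, for all $X$ at the same time.
The completion of $X$ along $C$ is the formal spectrum of a noetherian ring $B$; see \cite[10.6]{EGA}.
The maximal ideals of $B$ are the closed points of $C$, and the completed local rings of $B$ and $X$ at these points agree.
So $B$ is regular, and $X$ and $\Spec B$ have the same lci subschemes with support $C$.
Thus we may assume $X=\Spec B$.

The dimension $n\ge2$ of $\OO_{X,p}$ is constant as $p$ runs over the closed points of a connected component of $C$.
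By Remark \ref{known}(1), we may assume that $C$ is connected.
If $\delta(C)=0$, then $C$ is irreducible and lci, and the same remark applies.
If $n=2$, then $\Gamma$ is a Cartier divisor.

Let $n\ge3$, and let $\m$ be the maximal ideal of $B$ at a singular point of $C$.
Let $X'$ be the blow-up of $X$ at $\m$.
The strict transform $C'$ is finite and birational over $C$, and is an admissible curve with $\delta(C')<\delta(C)$.
By induction there is an lci subscheme $Z\subseteq X'$ whose cycle is a positive multiple of the strict transform of $\Gamma$.
It is finite over $X$.
Let $\I$ be its ideal sheaf, and put $\mathcal{N}=\I/\I^2$, a vector bundle of rank $r+1=n-1$ on $Z$.

Apply Theorem \ref{key} to the base change of $Z$ to $R=\widehat{B_\m}$.
We take $d$ so large that $\H^0(X',\I(j))\to\H^0(Z,\mathcal{N}(j))$ is surjective for all $j\ge d$.
Since cohomology commutes with flat base change, we can choose $F_i'$ as in that theorem inside $\H^0(X',\I(d_i))$.
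They define a map
$$
\textstyle\phi:\mathcal{P}=\bigoplus_{i=1}^r\OO_Z(-d_i)\to\mathcal{N},
$$
which is split injective modulo $\m^M$ by Theorem \ref{key}(1).

Write $\mathcal{N}\cong\mathcal{P}\oplus\LL$ with $\LL$ invertible.
This is a sum of $r+1$ invertible modules.
Over the artinian ring $\OO_Z/\m^M\OO_Z$, the elementary automorphisms of this sum generate $\mathrm{SL}_{r+1}$, which acts transitively on split injections of a free module of rank $r$.
Elementary automorphisms lift to $Z$.
Hence there is a split injection $\phi':\mathcal{P}\to\mathcal{N}$ congruent to $\phi$ modulo $\m^M$.
By the choice of $d$, we can add elements of $\m^M\H^0(X',\I(d_i))$ to the $F_i'$ so that they induce $\phi'$.

Now the ideal sheaf $(F_1',\dots,F_r')+\I^K$ defines an lci subscheme $Z^*$ of $X'$ with $[Z^*]=K[Z]$.
Let $J\subseteq B$ define its scheme-theoretic image in $X$.
This image has a positive multiple of $\Gamma$ as its cycle, and is lci away from $\m$.
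As $Z^*$ has no associated point over $\m$, the ring $R/JR$ has positive depth.
So does $R/(F_1',\dots,F_r',G)$, where $G$ is given by Theorem \ref{key}(2).
The two ideals agree on the punctured spectrum, and hence they are equal.
Therefore $J_\m$ is generated by $n-1$ elements, and the proof is complete.
\end{proof}

\begin{cor}\label{curve}
Let $k$ be an algebraically closed field, and let $n\ge2$.
\begin{enumerate}[\rm(1)]
\item
Let $R$ be an excellent regular local ring of dimension $n$ with residue field $k$.
If $\dim R/I=1$, then $\ara I=n-1$.
\item
Every curve in $\A_k^n$ is the zero set of $n-1$ polynomials.
\end{enumerate}
\end{cor}

\begin{proof}
The curves in question are admissible.
So (1) is immediate from Theorem \ref{lci}.
Assertion (2) is clear for $n=2$, and for $n\ge3$ it follows from Theorem \ref{lci} and Remark \ref{known}(2)(3).
\end{proof}

On a smooth affine variety, the only obstruction lies in the Chow group.

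\begin{thm}\label{chow}
Let $X=\Spec B$ be a smooth affine variety of dimension $n\ge2$ over an algebraically closed field of characteristic zero.
A curve $C\subseteq X$ with irreducible components $C_1,\dots,C_s$ is the zero set of $n-1$ elements of $B$ if and only if $\sum a_i[C_i]=0$ in $\CH_1(X)$ for some positive integers $a_i$.
\end{thm}

\begin{proof}
The cycle of a complete intersection is rationally equivalent to zero, which gives the ``only if'' part.
The converse is clear for $n=2$, so let $n\ge3$.
By Theorem \ref{lci} and Remark \ref{known}(2), there is an lci subscheme $Z=\Spec B/J$ with support $C$ such that $J/J^2$ is free and $[Z]=0$ in $\CH_1(X)$.
As the normal bundle is trivial, the Riemann--Roch theorem gives $\operatorname{ch}(B/J)=[Z]=0$.
The Chern character is an isomorphism after tensoring with $\mathbb{Q}$, so $[B/J]$ is torsion in $K_0(B)$; see \cite[Chapter 18]{Fu}.
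By Remark \ref{known}(1) we may assume $[B/J]=0$.
By Remark \ref{known}(3), some ideal with zero set $C$ is a quotient of a stably free module of rank $n-1$.
By the theorem of Fasel, Rao and Swan \cite{FRS}, every stably free $B$-module of rank $n-1$ is free.
\end{proof}

\section{Closed subsets of higher dimension}

The following proposition passes from a hypersurface section of a closed set to the set itself, without increasing the number of equations.

\begin{prop}\label{step}
Let $B$ be a ring, $I$ an ideal and $t_0\in B$.
Put $V=\V(I)$ and $V_1=V\cap\V(t_0)$.
Suppose that:
\begin{enumerate}[\rm(a)]
\item
there are $b_1,\dots,b_r\in I$ which generate $I$ at every point of $V\setminus V_1$;
\item
there are $s_1,\dots,s_r,s\in B$ such that $V_1=\V(s_1,\dots,s_r,s)$ and $V_1$ is open in $V\cap\V(s_1,\dots,s_r)$.
\end{enumerate}
Then there are $r+1$ elements of $I$ whose zero set is the disjoint union of $V$ and a closed set.
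\end{prop}

\begin{proof}
Put $\a=(s_1,\dots,s_r)$.
By (b) we have $B/(I+\a)=B_1\times B_2$, where $t_0$ and $s$ are nilpotent in $B_1$, and $s$ is a unit in $B_2$.
So $t_0^m-s^m\in I+\a+(s^{m+1})$ for large $m$, and there is $t\in B$ with
$$
t\equiv t_0^m\pmod I,\qquad t\equiv s^m(1+cs)\pmod\a
$$
for some $c\in B$.
Then $V\cap\V(t)=V_1$, and $\V(\a,t)=V_1\cup T$ where $T=\V(\a,1+cs)$.
The set $T$ is disjoint from $V$, because $T\cap V\subseteq V_1\subseteq\V(s)$.

Each $s_i$ vanishes on $V_1=\V(I^2+(t))$.
Hence a power of $s_i$ is congruent modulo $t$ to an element $g_i\in I^2$.
Put $F_i=g_i+tb_i\in I$.
Then $\V(F_1,\dots,F_r,t)=V_1\cup T$.
By (a) and Nakayama's lemma, the $F_i$ generate $I$ at every point of $V\setminus V_1$.
So the ideal $\cc=(F_1,\dots,F_r):I$ satisfies
$$
\V(F_1,\dots,F_r)=V\cup\V(\cc),\qquad V\cap\V(\cc)\subseteq\V(t).
$$
By the second relation, a positive power of $t$ is congruent modulo $\cc$ to an element $G\in I$.
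We obtain
$$
V\subseteq\V(F_1,\dots,F_r,G)=V\cup\V(\cc,t)\subseteq V\cup T,
$$
which proves the assertion.
\end{proof}

We can now show that the Hartshorne--Lichtenbaum vanishing comes from equations.

\begin{thm}\label{local}
Let $(R,\m)$ be an excellent regular local ring of dimension $n\ge2$ with algebraically closed residue field.
The following are equivalent for a proper ideal $I$.\\
{\rm(a)} $\ara I\le n-1$.\quad
{\rm(b)} $\cd I\le n-1$.\quad
{\rm(c)} $\supp^{-1}\mathrm{D}(I)$ is $(n-1)$-wide.\quad
{\rm(d)} $\dim R/I>0$.
\end{thm}

\begin{proof}
The \v{C}ech complex shows (a) $\Rightarrow$ (b), and (b) $\Rightarrow$ (d) holds since $\H_\m^n(R)\ne0$.
The equivalence (b) $\Leftrightarrow$ (c) is \cite[Theorem 4.9(3)]{MNTTY}.

We prove (d) $\Rightarrow$ (a) by induction on $e=\dim R/I$.
We may assume that $I$ is a nonzero radical ideal.
Put $V=\V(I)$ and $r=n-2$.
The case $e=1$ is Corollary \ref{curve}(1).
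Suppose $e=n-1$.
Then $V=\V(h)\cup V'$ for some $h\in R$, where $V'$ is the union of the components of codimension at least two.
The set $V'$ is empty or has positive dimension, so it is defined by $n-1$ elements.
Multiplying them by $h$ gives equations for $V$.

Suppose $2\le e\le r$.
At the generic point of each $e$-dimensional component of $V$, the ideal $I$ is generated by $n-e\le r$ elements.
Choose $b_1,\dots,b_r\in I$ generating $I$ at all these points.
By prime avoidance there is $t_0\in\m\cap((b_1,\dots,b_r):I)$ vanishing at none of them.
Then $V_1=V\cap\V(t_0)$ has dimension $e-1$, so it is the zero set of $r+1$ elements $s_1,\dots,s_r,s$ by induction.
The ideal of $R/I$ which they generate has analytic spread at most $e\le r$.
Since the residue field is infinite, after a general linear change of these elements we may assume that $s_1,\dots,s_r$ generate a reduction of that ideal.
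Then $V\cap\V(s_1,\dots,s_r)=V_1$, and Proposition \ref{step} applies.
As $R$ is local, a closed set disjoint from $V$ is empty.
Thus $\ara I\le r+1$.
\end{proof}

The same induction works in affine space.

\begin{thm}\label{affine}
Let $k$ be an algebraically closed field, and let $n\ge2$.
A closed subset $V$ of $\A_k^n$ is the zero set of $n-1$ polynomials if and only if it has no isolated point.
\end{thm}

\begin{proof}
The ``only if'' part follows from Krull's height theorem.
For the converse we may assume $\emptyset\ne V\ne\A^n_k$, and use induction on $e=\dim V$.
The case $e=1$ is Corollary \ref{curve}(2), and the case $e=n-1$ is handled as in the proof of Theorem \ref{local}.
So let $2\le e\le r=n-2$, and let $I$ be the radical ideal of $V$.

Choose $b_1,\dots,b_r\in I$ generating $I$ at the generic points of the $e$-dimensional components.
Choose $t_0\in(b_1,\dots,b_r):I$ which vanishes at none of these points, but vanishes on all the other components.
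Then $V_1=V\cap\V(t_0)$ is the union of those other components and a set which is empty or of pure dimension $e-1\ge1$.
So $V_1$ has no isolated point, and by induction $V_1=\V(s_1,\dots,s_r,s)$.

The morphism $(s_1:\cdots:s_r:s):V\setminus V_1\to\PP_k^r$ has finite or empty general fibre, since $e\le r$.
After a linear change of the $r+1$ polynomials, $V\cap\V(s_1,\dots,s_r)$ is thus the union of $V_1$ and a finite set of closed points.
Hence Proposition \ref{step} applies.
It gives $n-1$ polynomials generating an ideal $J\cap J'$ with $\V(J)=V$ and $J+J'=(1)$.
These polynomials generate $J/J^2$, and Remark \ref{known}(3) shows $\ara J\le n-1$.
\end{proof}

The Hartshorne--Lichtenbaum theorem holds for all complete local domains.
We close with a standard example showing that, in contrast, regularity cannot be dropped from Theorem \ref{local}.

\begin{ex}
Let $R$ be the completed local ring at the vertex of the cone over a smooth plane cubic over $\mathbb{C}$, with a flex as the origin of the group law.
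Let $I$ be the prime ideal of the line over a point of infinite order.
Then $\dim R=2$ and $\cd I=1$.
However, $I$ has infinite order in the divisor class group of $R$, so $\ara I=2$.
\end{ex}

\begin{thebibliography}{99}
\bibitem{As}
M. Asgharzadeh, Formal curves are set theoretic complete intersections, preprint, arXiv:1707.07982.
\bibitem{Bo}
M. Boraty\'nski, A note on set-theoretic complete intersection ideals, {\em J. Algebra} {\bf 54} (1978), 1--5.
\bibitem{Br}
H. Bresinsky, Monomial space curves in $\A^3$ as set-theoretic complete intersections, {\em Proc. Amer. Math. Soc.} {\bf 75} (1979), 23--24.
\bibitem{CN}
R. C. Cowsik and M. V. Nori, Affine curves in characteristic $p$ are set theoretic complete intersections, {\em Invent. Math.} {\bf 45} (1978), 111--114.
\bibitem{DT}
H. Dao and S. Takagi, On the relationship between depth and cohomological dimension, {\em Compos. Math.} {\bf 152} (2016), 876--888.
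\bibitem{EE}
D. Eisenbud and E. G. Evans, Jr., Every algebraic set in $n$-space is the intersection of $n$ hypersurfaces, {\em Invent. Math.} {\bf 19} (1973), 107--112.
\bibitem{EH}
D. Eisenbud and J. Harris, Limit linear series: basic theory, {\em Invent. Math.} {\bf 85} (1986), 337--371.
\bibitem{EM}
E. Esteves and N. Medeiros, Limit canonical systems on curves with two components, {\em Invent. Math.} {\bf 149} (2002), 267--338.
\bibitem{FRS}
J. Fasel, R. A. Rao and R. G. Swan, On stably free modules over affine algebras, {\em Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 116} (2012), 223--243.
\bibitem{Fe}
D. Ferrand, Courbes gauches et fibr\'es de rang $2$, {\em C. R. Acad. Sci. Paris S\'er. A-B} {\bf 281} (1975), A345--A347.
\bibitem{Fu}
W. Fulton, {\em Intersection theory}, Springer-Verlag, Berlin, 1984.
\bibitem{GS}
M. Granger and M. Schulze, Deforming monomial space curves into set-theoretic complete intersection singularities, arXiv:1804.01316.
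\bibitem{EGA}
A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique I, {\em Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 4} (1960).
\bibitem{H}
R. Hartshorne, Cohomological dimension of algebraic varieties, {\em Ann. of Math. (2)} {\bf 88} (1968), 403--450.
\bibitem{HL}
C. Huneke and G. Lyubeznik, On the vanishing of local cohomology modules, {\em Invent. Math.} {\bf 102} (1990), 73--93.
\bibitem{KMM}
J. Koll\'ar, Y. Miyaoka and S. Mori, Rationally connected varieties, {\em J. Algebraic Geom.} {\bf 1} (1992), 429--448.
\bibitem{L1}
G. Lyubeznik, The number of equations needed to define an algebraic set, {\em Bull. Amer. Math. Soc.} {\bf 19} (1988), 273--276.
\bibitem{L2}
G. Lyubeznik, The number of defining equations of affine algebraic sets, {\em Amer. J. Math.} {\bf 114} (1992), 413--463.
\bibitem{Ma}
L. Ma, Local cohomological dimension and depth in mixed characteristic, preprint, arXiv:2608.08092.
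\bibitem{MNTTY}
H. Matsui, T. T. Nam, R. Takahashi, N. M. Tri and D. N. Yen, Cohomological dimensions of specialization-closed subsets and subcategories of modules, arXiv:1912.05776.
\bibitem{Moh}
T. T. Moh, A result on the set-theoretic complete intersection problem, {\em Proc. Amer. Math. Soc.} {\bf 86} (1982), 19--20.
\bibitem{MK}
N. Mohan Kumar, On two conjectures about polynomial rings, {\em Invent. Math.} {\bf 46} (1978), 225--236.
\bibitem{Mu}
M. P. Murthy, Zero cycles and projective modules, {\em Ann. of Math. (2)} {\bf 140} (1994), 405--434.
\bibitem{O}
A. Ogus, Local cohomological dimension of algebraic varieties, {\em Ann. of Math. (2)} {\bf 98} (1973), 327--365.
\bibitem{PS}
C. Peskine and L. Szpiro, Dimension projective finie et cohomologie locale, {\em Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 42} (1973), 47--119.
\bibitem{Sc}
A. Scheffelin, The second vanishing theorem in ramified mixed characteristic, preprint, arXiv:2606.26867.
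\bibitem{St}
U. Storch, Bemerkung zu einem Satz von M. Kneser, {\em Arch. Math. (Basel)} {\bf 23} (1972), 403--404.
\bibitem{Sz}
L. Szpiro, {\em Lectures on equations defining space curves}, Tata Institute of Fundamental Research, Bombay, 1979.
\bibitem{V}
M. Varbaro, Cohomological and projective dimensions, {\em Compos. Math.} {\bf 149} (2013), 1203--1210.
\end{thebibliography}
\end{document}
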